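\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\area}{\mathrm{Area}}

\title{Effective compactness of self-shrinkers in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that all the topology of an embedded self-shrinker of genus $g$ in $\R^3$ lies in the ball of radius $e^{C(g+1)}$, where $C$ is universal. We obtain bounds of the same form for the number of ends, the curvature and the distance between sheets. We also show that a self-shrinker whose genus grows sublinearly with the radius has finite topology.
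\end{abstract}
\maketitle

\section{Introduction}

A \emph{self-shrinker} is a surface $\Sigma\subset\R^3$ whose mean curvature and unit normal satisfy
\[
H=\tfrac12\langle x,\nu\rangle .
\]
We always take it to be smooth, connected, properly embedded and without boundary. These surfaces are the singularity models of mean curvature flow \cite{Hui,Ilm,BK}. Brendle \cite{Br2} classified those of genus zero. In higher genus there are many examples, such as those in \cite{KKM,SZ}, and a basic question is how much of their geometry the genus controls.

Colding and Minicozzi \cite{CM2} proved smooth local compactness under bounds on genus and entropy. A.~Sun and Z.~Wang \cite{SW} proved that no genus escapes to infinity in such a limit. They deduced that a self-shrinker of genus $g$ and entropy at most $\Lambda$ consists of annuli and disks outside a ball of some radius $R(\Lambda,g)$, and that its number of ends is bounded in terms of $\Lambda$ and $g$. These arguments are by contradiction and say nothing about the size of the constants. Our main result determines how the radius may grow with $g$.

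\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. Let $\Sigma\subset\R^3$ be a self-shrinker of genus $g$, and let $R=e^{C(g+1)}$. Then:
\begin{enumerate}
\item $F_{x,t}(\Sigma)\le 5/3$ whenever $|x|\ge R$ and $0<t\le1$;
\item every critical point of $|x|$ on $\Sigma\setminus B_R$ is a nondegenerate local maximum.
\end{enumerate}
In particular, for each regular value $\rho\ge R$ of $|x|$, the surface $\Sigma\setminus B_\rho$ is a finite disjoint union of annuli and disks.
\end{theorem}

Here $F_{x,t}$ is the Gaussian area, defined in \eqref{Fdef}. What matters about $5/3$ is that it is less than $2$.

\begin{corollary}\label{ends}
A self-shrinker of genus $g$ in $\R^3$ has at most $e^{C(g+1)}$ ends.
\end{corollary}

The geometry inside the ball is controlled in the same way. Linear growth of the curvature, without an explicit constant, is due to Song \cite{Song}; see also \cite[Appendix A]{SW}.

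\begin{theorem}\label{curv}
Let $\Sigma\subset\R^3$ be a self-shrinker of genus $g$. For every $x\in\Sigma$, the two open balls of radius $e^{-C(g+1)}(1+|x|)^{-1}$ tangent to $\Sigma$ at $x$ are disjoint from $\Sigma$. In particular, $|A|\le \sqrt2\,e^{C(g+1)}(1+|x|)$.
\end{theorem}

Theorems \ref{main} and \ref{curv} contain the compactness theorems of \cite{CM2,SW}. The exponential rate in Theorem \ref{main}(1) and Theorem \ref{curv} cannot be improved. Indeed, in the doubled planes of genus $g$ constructed by Shao and Zou \cite{SZ}, the waists of the necks and the angle between the two ends are exponentially small in $g$. We do not know whether Theorem \ref{main}(2) is sharp, and we do not expect Corollary \ref{ends} to be.

\medskip
L.~Wang \cite{Wang} proved that the ends of a self-shrinker of finite topology are conical or cylindrical, and \cite{SW} extended this to finite genus. It is not known whether infinite genus can occur. Our method shows that it cannot occur sparsely.

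\begin{theorem}\label{finite}
If $\Sigma\subset\R^3$ is a self-shrinker and the genus of $\Sigma\cap B_\rho$ is $o(\rho)$ as $\rho\to\infty$, then $\Sigma$ has finite topology.
\end{theorem}

\noindent\emph{Outline of the proof.}
Where $|x|$ has a saddle far from the origin, the Gaussian area is at least about $2$. We must therefore bound the distance over which two sheets of $\Sigma$ can follow a ray together.

We measure the closeness of sheets by a function $\mu$, which is comparable to the reciprocal of the radius of the largest pair of tangent balls. It is a modification of the function in Andrews' noncollapsing estimate \cite{And,ALM}, and we use the gradient term found by Brendle \cite{Br1}. Along the flow $\sqrt{-t}\,\Sigma$ it satisfies
\[
(\partial_t-\Delta)\log\mu\le C|A|^3/\mu-\tfrac14|\nabla\log\mu|^2 .
\]
The modification replaces the usual error $|A|^2$ by $|A|^3/\mu$, which is small on nearly parallel sheets. Treating the logarithm of a separation function as a supersolution is an idea of Bamler and Kleiner \cite{BK}. It is a nonlinear form of the Jacobi field arguments in \cite{CM2,Wang}.

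To control the error, we intersect $\Sigma$ with planes through the origin, as in \cite{Br2}. A count of saddles in the spirit of Morse--Rad\'o theory \cite{HMW} shows that the Gauss image of $\{H=0\}$ has length $O(g+1)$. Kato's inequality for $H$ turns this into a bound for the error summed over \emph{all} scales along a ray. This step is analogous to the decay of total curvature at inflection points in curve shortening flow \cite{Alt}.

The instability of self-shrinkers shows that $\log\mu$ has Gaussian mean at most $C(g+1)$. Each dyadic scale at which sheets stay together uses up a fixed part of this amount. So the sheets separate after $O(g+1)$ scales.

\medskip
Section \ref{s:prelim} lists the known results that we use. In Section \ref{s:main} we reduce Theorems \ref{main} and \ref{finite} to a density estimate along rays. Section \ref{s:sep} introduces $\mu$, and Section \ref{s:nodal} studies the set $\{H=0\}$. The density estimate is proved in Section \ref{s:ray}, and Theorem \ref{curv} in Section \ref{s:curv}. Appendix \ref{s:app} derives the differential inequality for $\mu$.

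\section{Preliminaries}\label{s:prelim}

We write $A=d\nu$, $H=\operatorname{tr}A$, $r=|x|$, $w=e^{-r^2/4}$ and $\cL=\Delta-\frac12\langle x,\nabla\cdot\rangle$. The letters $C$ and $c$ denote positive universal constants. We let $g(\rho)$ be the genus of $\Sigma\cap B_\rho$. If $\Sigma$ has finite genus $g$, we put $G=g+1$.

\subsection{Gaussian area and monotonicity}
Set
\begin{equation}\label{Fdef}
F_{y,t}(\Sigma)=\frac1{4\pi t}\int_\Sigma e^{-|x-y|^2/4t},\qquad \lambda=\sup_{y,t}F_{y,t}(\Sigma).
\end{equation}
The entropy $\lambda$ of a self-shrinker is finite \cite{DX}, and $\area(\Sigma\cap B_s(y))\le C\lambda s^2$. By \cite{CM1}, $\lambda=F_{0,1}(\Sigma)\ge1$, the function $s\mapsto F_{sy,1+as^2}(\Sigma)$ is nonincreasing for $s\ge0$ while $1+as^2>0$, and
\begin{equation}\label{ident}
\cL H=(\tfrac12-|A|^2)H,\qquad \cL r^2=4-r^2 .
\end{equation}
Integrating $\operatorname{div}(x^T/r^2)=(8r^{-4}-2r^{-2})H^2$ against radial cutoffs gives
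\begin{equation}\label{H2}
\int_{\Sigma\setminus B_1}H^2r^{-2}\le C\lambda .
\end{equation}

Let $M_t=\sqrt{-t}\,\Sigma$. Given $x_0\in\R^3$ and $t<t_0\le0$, put
\[
\tau=t_0-t,\qquad \Phi=\frac{e^{-|x-x_0|^2/4\tau}}{4\pi\tau},\qquad \phi=H-\frac{\langle x-x_0,\nu\rangle}{2\tau},\qquad \Theta(t)=\int_{M_t}\Phi\le\lambda .
\]
Huisken's formula \cite{Hui} with a weight $u$ is
\begin{equation}\label{huisken}
\frac d{dt}\int_{M_t}u\,\Phi=\int_{M_t}\big((\partial_t-\Delta)u-\phi^2u\big)\Phi .
\end{equation}
In particular, $\Theta$ is nonincreasing and $\iint\phi^2\Phi\le\lambda$. If a function $u$ on $\Sigma$ is extended as $u(x/\sqrt{-t})$, then $(\partial_t-\Delta)u=\cL u/t$.

We apply \eqref{huisken} to locally Lipschitz functions that satisfy differential inequalities in the sense of distributions. The pullback of $\Phi$ to $\Sigma$ is at most $C_te^{C_tr}w$. Hence cutoffs at infinity can be removed whenever $u,\nabla u\in L^2(w)$.

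\subsection{Entropy and total curvature}
Brendle and Tsiamis \cite{BT}, extending \cite{DX}, proved that every self-shrinker satisfies
\begin{equation}\label{poincare}
\int_\Sigma(u-\bar u)^2w\le4\int_\Sigma|\nabla u|^2w ,
\end{equation}
where $\bar u$ is the mean of $u$ with respect to $w$. By truncation, this applies whenever the right side is finite.

As in \cite{DX}, the argument of Yang and Yau \cite{YY} then bounds the entropy. A surface of genus $g$ embeds conformally in a closed Riemann surface of genus $g$, which has a holomorphic map to $S^2$ of degree at most $G$. After a M\"obius transformation, the coordinates of this map have mean zero. Applying \eqref{poincare} to them gives
\begin{equation}\label{entropy}
\lambda\le8G .
\end{equation}
We also use Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{Ilm}:
\begin{equation}\label{GB}
\int_{\Sigma\cap B_s(y)}|A|^2\le C\Big(\int_{\Sigma\cap B_{2s}(y)}H^2+\operatorname{genus}(\Sigma\cap B_{2s}(y))+\lambda\Big).
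\end{equation}

\subsection{Limits and ends}

\begin{theorem}[{\cite[Section 4]{Ilm}}]\label{ilmanen}
Let $S_i\subset\R^3$ be smooth properly embedded surfaces. Suppose that in each ball their areas and the integrals $\int_{S_i}|A|^2$ are bounded, and that $\int_{S_i}(H-\frac12\langle x,\nu\rangle)^2\to0$. Then a subsequence converges to an integral varifold. Away from a discrete set, the limit is a smooth embedded solution of the self-shrinker equation with locally constant multiplicity.
\end{theorem}

\begin{theorem}[\cite{Wang}]\label{wang}
Each end $E$ of a self-shrinker of finite topology is of one of two types. Either $\rho^{-1}E$ converges in $C^\infty_{loc}(\R^3\setminus\{0\})$ to the cone over a smooth closed curve as $\rho\to\infty$, or, for some unit vector $y$, $E-\rho y$ converges in $C^\infty_{loc}$ to the cylinder of radius $\sqrt2$ with axis $\R y$.
\end{theorem}

\begin{theorem}[{\cite{Her}; see \cite[Theorem B.1]{SW}}]\label{bowl}
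A properly embedded translating soliton in $\R^3$ with entropy less than $2$ is a plane or a bowl soliton.
\end{theorem}

A properly embedded minimal surface in $\R^3$ with entropy less than $2$ is a plane. Indeed, its tangent cone at infinity is a cycle mod $2$, so it has no triple junctions and must be a plane of multiplicity one.

\section{Main results}\label{s:main}

All our statements are trivial for planes. From now on, $\Sigma$ is a self-shrinker which is not a plane and which satisfies $g(\rho)=o(\rho)$. The following estimate is proved in Section \ref{s:ray}.

\begin{theorem}\label{ray}
There is $R_1\ge1$ such that $F_{R_1y,1}(\Sigma)\le8/5$ for every unit vector $y$. If $\Sigma$ has finite genus, we may take $R_1=e^{CG}$.
\end{theorem}

To pass from density to topology we use the blow-up argument of \cite[Sections 2 and 4]{SW}.

\begin{lemma}\label{low}
There is a universal $R_0$ with the following property. Suppose that $x\in\Sigma$, $|x|\ge R_0$, and $F_{y,t}(\Sigma)\le5/3$ for all $y\in B_1(x)$ and $t\le1$. Then the two tangent balls of radius $1/(R_0|x|)$ at $x$ miss $\Sigma$. If $x$ is a critical point of $r$, it is a nondegenerate local maximum.
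\end{lemma}

\begin{proof}
Take counterexamples $(\Sigma_i,x_i)$ with $R_0=i$, and put $S_i=\frac12|x_i|(\Sigma_i-x_i)$. The mean curvatures of $S_i$ are locally uniformly bounded. So are their second fundamental forms, since otherwise a further blow-up would give a nonflat properly embedded minimal surface of entropy at most $5/3$.

A subsequence therefore converges smoothly to a surface $S$ with $H=\langle e,\nu\rangle$, where $e=\lim x_i/|x_i|$. Since $5/3<2$, the limit is embedded and has multiplicity one. This gives the first conclusion for large $i$.

If the $x_i$ are critical points, then $\nu(0)=\pm e$ on $S$, so $H(0)\ne0$. By Theorem \ref{bowl}, $S$ is a bowl with its tip at $0$. The Hessian of $r^2/2$ at $x_i$ is then $I-\langle x_i,\nu\rangle A=-\frac14|x_i|^2(I+o(1))$. So the second conclusion also holds for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{finite}]
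Let $|x|\ge5R_1$ and $t\le1$. Put $y=x/|x|$ and $t'=1-(1-t)R_1^2/|x|^2\in[\frac{24}{25},1]$. By monotonicity,
\[
F_{x,t}(\Sigma)\le F_{R_1y,t'}(\Sigma)\le\frac1{t'}F_{R_1y,1}(\Sigma)\le\frac53 .
\]
By Lemma \ref{low}, all critical points of $r$ with $r\ge5R_1+R_0+1$ are nondegenerate maxima. Let $\rho$ be a regular value in this range. Since $r$ is proper, Morse theory shows that each component of $\Sigma\setminus B_\rho$ is a disk or is diffeomorphic to $S^1\times[0,\infty)$. There is one component for each circle of $\Sigma\cap\partial B_\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ends}]
Take a regular value $\rho\in[R,R+1]$. Each annulus of $\Sigma\setminus B_\rho$ contains a point with $r=\rho+1$. Since $|H|\le r/2$, the annulus has area at least $cR^{-2}$ within distance $1/R$ of that point. The total area in $B_{\rho+2}$ is at most $C\lambda R^2$. So there are at most $C\lambda R^4$ annuli, and \eqref{entropy} finishes the proof.
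\end{proof}

\section{The separation function}\label{s:sep}

Let $\delta>0$ be a small universal constant, to be fixed in Appendix \ref{s:app}. Choose a smooth function $f$ on $[-1,1]$ with
\[
f(s)=s\ \text{ for }s\le1-2\delta,\qquad f'(s)=0\ \text{ for }s\ge1-\delta,\qquad 0\le f'\le1,\qquad |f''|\le2/\delta .
\]
On a properly embedded surface $S$ define
\[
Z_\pm(x,y)=\frac2{|x-y|}\,f\Big(\pm\frac{\langle x-y,\nu(x)\rangle}{|x-y|}\Big),\qquad
\mu_\pm(x)=\max\Big\{0,\sup_{y\in S\setminus\{x\}}Z_\pm(x,y)\Big\},
\]
and put $\mu=\mu_++\mu_-$ and $v=\log\mu$. If $S$ is not a plane, then $\mu>0$ everywhere. We need three elementary properties.

\begin{enumerate}
\item[(P1)] Letting $y\to x$ shows that the principal curvatures lie in $[-\mu_-,\mu_+]$. Hence $|A|\le2\mu$.
\item[(P2)] The two tangent balls of radius $1/(2\mu(x))$ at $x$ miss $S$. Conversely, if the two tangent balls of radius $s$ miss $S$, then $\mu(x)\le2/s$.
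\item[(P3)] The function $\mu$ is locally Lipschitz and locally semiconvex. Where $S$ is a single graph in a ball, the constants depend only on the radius and on bounds for the derivatives of the graph.
\end{enumerate}

To see (P3), write $\mu_\pm$ as a supremum of functions of $x$ that are uniformly bounded in $C^2$. For distant points $y$ use $Z_\pm(x,y)$. For nearby points use $Z_\pm(x,x+h)$ in graph coordinates, which is a smooth function of $(x,|h|,h/|h|)$.

\begin{proposition}\label{pde}
In the sense of distributions,
\begin{equation}\label{parab}
(\partial_t-\Delta)v\le C|A|^3/\mu-\tfrac14|\nabla v|^2\quad\text{on }M_t .
\end{equation}
Equivalently, $\cL v\ge\frac12+\frac14|\nabla v|^2-C|A|^3/\mu$ on $\Sigma$.
\end{proposition}

The proof is in Appendix \ref{s:app}. Multiply the second inequality by $\chi^2w$, where $\chi$ is Lipschitz with compact support, and integrate by parts. This gives
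\begin{equation}\label{riccati}
\int_\Sigma\big(\tfrac12+\tfrac18|\nabla v|^2\big)\chi^2w\le8\int_\Sigma|\nabla\chi|^2w+C\int_\Sigma\frac{|A|^3}\mu\chi^2w .
\end{equation}

\begin{proposition}\label{core}
We have $v,\nabla v\in L^2(w)$. If $\Sigma$ has finite genus, then
\[
\int_\Sigma\big(|\nabla v|^2+(v-\bar v)^2\big)w\le CG\qquad\text{and}\qquad \bar v\le CG .
\]
\end{proposition}

\begin{proof}
By \eqref{GB} and $|H|\le r/2$, the integral $\int|A|^2w$ is finite. For finite genus it is at most $CG$. Let $\chi\to1$ in \eqref{riccati}, and use (P1) and \eqref{poincare}. This proves everything except the bound on $\bar v$.

Suppose that $V=\bar v\ge KG$, with $K$ large. We test \eqref{riccati} with a product $\chi=\chi_1\chi_2\chi_3$ of three cutoffs.

Fix a small $\varepsilon>0$. The area bounds give $L=L(\varepsilon)$ and a radial cutoff $\chi_1$ supported in $B_L$ such that
\[
\int(|\nabla\chi_1|^2+1-\chi_1^2)w\le\varepsilon\lambda .
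\]

Let $\chi_2=\min\{1,(4v/V-2)_+\}$. By the estimates already proved,
\[
\int(|\nabla\chi_2|^2+1-\chi_2^2)w\le CG/V^2\le C/K .
\]

Put $\eta=e^{-V/8}$. If $x\in\Sigma\cap B_L$ and $|A|(x)\ge1/\eta$, the point-picking argument of Choi and Schoen \cite{CS} gives $\int_{B_\eta(x)}|A|^2\ge c$. So these points are covered by at most $C_LG$ balls of radius $2\eta$. For each ball take the logarithmic cutoff which vanishes on it and equals $1$ at distance $\sqrt\eta$ from its center. Let $\chi_3$ be the minimum of these cutoffs. The area bounds give
\[
\int(|\nabla\chi_3|^2+1-\chi_3^2)w\le C_LG\lambda/V\le C_L\lambda/K .
\]

Where $\chi\ne0$ we have $|A|^3/\mu\le e^{3V/8-V/2}=\eta$. For large $K$, \eqref{riccati} therefore gives
\[
\tfrac14\int\chi^2w\le8\int|\nabla\chi|^2w\le(C\varepsilon+C_L/K)\lambda .
\]
On the other hand, $\int\chi^2w\ge(4\pi-\varepsilon-C_L/K)\lambda$. This is impossible if we choose first $\varepsilon$ small and then $K$ large.
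\end{proof}

\section{The nodal set of the mean curvature}\label{s:nodal}

Let $\cN=\{H=0\}$. Since $\Sigma$ is analytic and is not a plane, $\cN$ is a locally finite union of analytic arcs. Let $\ff$ be the measure $|A|\,ds$ on $\cN\setminus B_2$.

\begin{proposition}\label{count}
\textup{(a)} We have $\ff(B_\rho)=o(\rho)$.

\textup{(b)} If $\Sigma$ has finite genus, then $\ff(\R^3)\le CG$.
\end{proposition}

\begin{proof}
Take generic radii $1<\rho_0<2<\rho$, and let $S=\Sigma\cap\{\rho_0\le r\le\rho\}$. For a unit vector $e$, let $\vartheta_e$ be the angle of rotation about the axis $\R e$. For almost every $e$ the following numbers are finite:
\begin{itemize}
\item $n$, the number of points of $S\cap\R e$;
\item $P$, the number of interior critical points of $\vartheta_e|_S$;
\item $N$, the number of points of $\partial S$ at which $\vartheta_e|_S$ has a local extremum;
\item $W$, the number of circles of $\partial S$ that wind around the axis.
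\end{itemize}

\smallskip\noindent\textbf{Step 1:} \emph{$P\le n+2g(\rho)+N+W$ for almost every $e$.}

The interior critical points are those at which the tangent plane contains $x$ and $e$. Equivalently, $H=0$ and $\langle\nu,e\rangle=0$. The Hessian of $\vartheta_e$ there is a nonzero multiple of $A$. It is trace-free, and by Sard's theorem it is nonzero for almost every $e$. So these points are nondegenerate saddles.

The field $(e\times x)^T$ is a positive multiple of $\nabla\vartheta_e$ off the axis, and it has index $1$ at each point of $S\cap\R e$. The Poincar\'e--Hopf formula with boundary gives
\[
\chi(S)=n-P+m-M .
\]
Here $m$ and $M$ count the minima and maxima of $\vartheta_e|_{\partial S}$ at which $\nabla\vartheta_e$ points into $S$. The number of remaining maxima is $N-m$. Each circle that does not wind around the axis carries a maximum, so $\partial S$ has at most $W+M+N-m$ circles. Thus $\chi(S)\ge-2g(\rho)-(W+M+N-m)$, which proves Step 1.

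\smallskip\noindent\textbf{Step 2:} \emph{Averaging over $e$, and the proof of \textup{(a)}.}

Along $\cN$, the map $d\nu$ multiplies all lengths by $|A|/\sqrt2$. By Crofton's formula, $\ff(B_\rho)$ is at most $C$ times the average of $P$.

The radial projection of $\Sigma$ to the unit sphere has Jacobian $2|H|/r^3$. By \eqref{H2} and the Cauchy--Schwarz inequality, the average of $n$ is at most $C\lambda$.

Put $\sigma=\langle x,\nu\rangle/r=2H/r$. Let $\kappa$ be the geodesic curvature of $\Sigma\cap\partial B_s$ in $\partial B_s$, with its sign fixed by $A(T,T)=\sigma/r+|\nabla r|\kappa$, where $T$ is the unit tangent. Crofton's formula for the dual curves bounds the average number of tangencies with the meridians by $C\int|\kappa|$. A circle of length $l$ in $\partial B_s$ winds around the axis with probability at most $Cl/s$. So the part of $\partial S$ in $\partial B_s$ contributes at most $Cb(s)$ to the average of $N+W$, where
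\[
b(s)=\int_{\Sigma\cap\partial B_s}\Big(|\kappa|+\frac1r\Big).
\]
By the coarea formula,
\[
\int_s^{2s}b\le\int_{\Sigma\cap(B_{2s}\setminus B_s)}\Big(|A|+\frac2r\Big).
\]
Choose $\rho_0$ with $b(\rho_0)\le C(\lambda+\int_{B_2}|A|^2)$. By \eqref{H2} and \eqref{GB}, $\int_{B_s}|A|^2=o(s^2)$, and hence $\int_{B_s}|A|=o(s^2)$. So every interval $[s,2s]$ contains a generic $\rho$ with $b(\rho)=o(s)$. Together with Step 1, this proves (a).

\smallskip\noindent\textbf{Step 3:} \emph{The proof of \textup{(b)}.}

Now $\Sigma$ has finite topology by \cite[Appendix A]{SW}, so Theorem \ref{wang} applies. Consider a nondegenerate critical point of $\vartheta_e$ restricted to $\Sigma\cap\partial B_\rho$. Orient $\Sigma$ so that $\vartheta_e$ increases in the direction $\nu$ there. The point is a maximum along the boundary exactly when $\kappa>0$. The outward conormal derivative of $\vartheta_e$ has the sign of $-\sigma$. Hence the point is counted by $N$ only if $H\kappa\le0$.

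On a cylindrical end, $H$ and $\kappa$ have the same nonzero limit. On a conical end, $\rho H$ and $\rho\kappa$ both converge to the geodesic curvature of the link. For almost every $e$, this curvature is nonzero at each point where the link is tangent to a meridian. So, for almost every $e$, the outer boundary contributes nothing to $N$ once $\rho$ is large.

Let $\rho\to\infty$ along radii for which $\Sigma\cap\partial B_\rho$ has length at most $C\lambda\rho$. Step 1 and Fatou's lemma give
\[
\ff(\R^3)\le C(\lambda+g+b(\rho_0))\le CG . \qedhere
\]
\end{proof}

For the rest of the paper, $|x_0|=1$ and $-1\le t_0\le0$. With a universal constant $C_0$ to be chosen below, define
\[
\cE(t)=\int_{M_t}\big(\phi^2+|A|^2\one_{\{|A|>C_0|H|\}}\big)\Phi .
\]

\begin{proposition}\label{error}
\textup{(a)} If $t_0=0$, then $\int_{-2}^{-T}\cE\,dt=o(\log\frac1T)$ as $T\to0$, uniformly in $x_0$.

\textup{(b)} If $\Sigma$ has finite genus, then $\int_{t_0-2}^{t_0-t_0^2}\cE\,dt\le CG$.
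\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{A Kato inequality.}

For $r\ge2$, \eqref{ident} gives
\[
\nabla\sigma=A\nabla r-\frac\sigma r\nabla r,\qquad
\cL\sigma=\Big(1-|A|^2-\frac{1+\sigma^2}{r^2}\Big)\sigma-\frac2r\langle\nabla r,\nabla\sigma\rangle .
\]
Put $B^2=|\nabla\sigma|^2+|A|^2|\sigma|$. We claim that $|A|\le C_1(|H|+B)$. This is clear if $|\sigma|\ge\frac12$. Otherwise $|\nabla r|\ge\frac12$, so $|A|\le C(|H|+|A\nabla r|)$, and $|A\nabla r|\le B+|H|$. We fix $C_0=2C_1$. Then $|A|\le C_0B$ wherever $|A|>C_0|H|$.

On $\cN$ we have $|\nabla\sigma|=|A|/\sqrt2$. Therefore, as distributions on $\{r>2\}$,
\[
\cL\big(|\sigma|-\tfrac14\sigma^2\big)\le-\tfrac12B^2+|\sigma|+\frac2r|\nabla\sigma|+\sqrt2\,\ff
\le-\tfrac14B^2+|\sigma|+\frac4{r^2}+\sqrt2\,\ff .
\]
Let $U$ be the product of $|\sigma|-\frac14\sigma^2$ with a radial cutoff which vanishes on $B_2$ and equals $1$ outside $B_3$. Let $\fm$ be the sum of $\ff$ and the measure with density $1+|A|^2$ on $\Sigma\cap B_3$. Let $\fm_t$ be its image under $x\mapsto\sqrt{-t}\,x$. Then $0\le U\le1$, and on $M_t$ we obtain
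\begin{equation}\label{kato}
(\partial_t-\Delta)U\ge c|A|^2\one_{\{|A|>C_0|H|\}}-C\Big(\frac{|H|}{|x|}+\frac1{|x|^2}\Big)\one_{\{|x|\ge2\sqrt{-t}\}}-C\fm_t .
\end{equation}

Put $q=|x-x_0|/\sqrt\tau$, so that $|H|\le|\phi|+q/\sqrt\tau$. If $|x|\ge2\sqrt{-t}$, then $1/|x|\le2+q$; to see this, treat $|x|\ge\frac12$ and $|x|<\frac12$ separately and use $\tau\le-t$. For $\tau\le2$, the middle term of \eqref{kato} therefore has $\Phi$-integral at most $C\int\phi^2\Phi+C\lambda/\sqrt\tau$ in absolute value. By \eqref{huisken}, on any time interval $I$ where $\tau\le2$,
\begin{equation}\label{source}
\int_I\cE\,dt\le C\lambda+C\int_\Sigma\Big(\int_I\Phi(\sqrt{-t}\,X,t)\,dt\Big)d\fm(X).
\end{equation}

\smallskip\noindent\textbf{Step 2:} \emph{Each point of $\Sigma$ contributes for only a short time.}

Write $s=\sqrt{-t}$. Then $\Phi(sX,t)\le\tau^{-1}\exp(-(s|X|-1)^2/4\tau)$.

For (a) we have $\tau=s^2$. Substituting $u=1/s$, we see that the times with $\rho/2\le u\le\rho$ contribute to the inner integral in \eqref{source} at most
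\[
C\int_{\rho/2}^\rho e^{-(|X|-u)^2/4}\,\frac{du}u\le\frac C\rho\,e^{-(|X|-\rho)_+^2/8}.
\]
By Proposition \ref{count}(a), the $\fm$-integral of the right side tends to $0$ as $\rho\to\infty$. Summing over dyadic $\rho$ proves (a).

For (b), consider the times with $T\le\tau\le2T$, and put $s_T=\sqrt{|t_0|+T}$. Then $s_T\le s\le\sqrt2s_T$. If $s_T|X|\le\frac14$, these times contribute at most $Ce^{-1/(32T)}$ to the inner integral. Otherwise we integrate in $s$, and they contribute at most
\[
\frac{Cs_T}{T}\cdot\frac{\sqrt T}{|X|}\le\frac{Cs_T^2}{\sqrt T}=C\,\frac{|t_0|+T}{\sqrt T}.
\]
The sum of these bounds over dyadic $T$ between $t_0^2/2$ and $1$ is at most $C$. Finally, $\fm(\R^3)\le CG$ by Proposition \ref{count}(b) and \eqref{GB}.
\end{proof}

\section{Separation of sheets along a ray}\label{s:ray}

We keep the notation $q=|x-x_0|/\sqrt\tau$. Let $V=\max\{\bar v,0\}$, where the mean is taken on $\Sigma$. At the time when $\tau=2$, scaling and the Cauchy--Schwarz inequality give
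\begin{equation}\label{initial}
\int_{M_t}(v-V)_+\Phi\le D:=C\Big(\lambda\int_\Sigma(v-\bar v)^2w\Big)^{1/2}.
\end{equation}
By Proposition \ref{core}, $V$ and $D$ are finite. For finite genus, both are at most $CG$.

\begin{lemma}\label{decay}
Let $a(t)$ be locally Lipschitz, and put $\ell=e^a\sqrt\tau$. Then
\[
\frac d{dt}\int_{M_t}(v-a)_+\Phi+a'\int_{M_t\cap\{v>a\}}\Phi\le C\cE+\frac{C\Theta}{\ell\tau}.
\]
\end{lemma}

\begin{proof}
By \eqref{huisken} and \eqref{parab}, the left side is at most $C\int_{\{v>a\}}|A|^3\mu^{-1}\Phi$. Where $|A|>C_0|H|$, we use $|A|^3/\mu\le2|A|^2$. On the rest of $\{v>a\}$,
\[
|A|^3/\mu\le C\min\{H^2,|H|^3e^{-a}\}\le C\phi^2+C\tau^{-1}\beta q^2,\qquad \beta=\min\{1,q/\ell\}.
\]
Apply the first variation formula to the field $\beta\Phi\,(x-x_0)$. Since $q\,d\beta/dq\le\beta$, we get
\[
\tfrac12\int\beta q^2\Phi\le\int\big(3\beta+\beta q\sqrt\tau\,|\phi|\big)\Phi ,
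\]
and hence $\int\beta q^2\Phi\le12\int\beta\Phi+4\tau\int\phi^2\Phi$. The part of $12\int\beta\Phi$ where $q\ge5$ can be absorbed on the left. Thus
\begin{equation}\label{moment}
\int\beta q^2\Phi\le24\min\{1,5/\ell\}\,\Theta+8\tau\int\phi^2\Phi ,
\end{equation}
which proves the lemma.
\end{proof}

\begin{lemma}\label{single}
For each $\ell_0\ge1$ there is $\varepsilon=\varepsilon(\ell_0)>0$ with the following property. If $t_0=0$, $\tau\le1$, and
\[
\int_{M_t\cap\{\mu\sqrt\tau>\ell_0\}}\Phi+\frac{\tau\cE(t)}\varepsilon\le\frac{\Theta(t)}5 ,
\]
then $\Theta(t)\le8/5$.
\end{lemma}

\begin{proof}
Take counterexamples with $\varepsilon\to0$, rotated so that $x_0$ is fixed. Let $S_i$ be the surfaces $(M_t-x_0)/\sqrt\tau$, so that $\Theta=F_{0,1}(S_i)$. Call a point of $S_i$ \emph{good} if $\mu\le\ell_0$ there. The good points carry at least $4/5$ of the Gaussian area.

By (P1) and (P2), the normal segments of length $1/(4\ell_0)$ starting at good points are disjoint, and the normal exponential map has Jacobian at least $c$ on them. So the good points in $B_s$ have area at most $C\ell_0(1+s)^3$. It follows that $\Theta\le C\ell_0$.

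Letting $\ell\to0$ in \eqref{moment} shows that $\int_{S_i}r^2w$ is bounded. Hence $\int_{S_i}H^2w$ is bounded. By the definition of $\cE$, so is $\int_{S_i}|A|^2w$. Theorem \ref{ilmanen} gives a limit, and the bound on $\int r^2w$ shows that the Gaussian areas converge.

Since $t_0=0$, we have $\phi=\langle x_0,\nu\rangle/2\tau$ on $M_t$. Hence $\int_{S_i}\langle x_0,\nu\rangle^2w\to0$. The support of the limit is therefore the product of $\R x_0$ with a properly embedded self-shrinking curve. Each component of this curve is a line through $0$ or the circle of radius $\sqrt2$ \cite{AL}, and any two such curves meet. So the limit is a plane or a cylinder $S$, with some multiplicity $k$.

Consider good points $x_i\in S_i$ converging to a point of $S$. Their tangent balls of radius $1/(2\ell_0)$ converge to balls which miss $S$. So their tangent planes converge to that of $S$. It follows that, in a thin tubular neighborhood of any compact part of $S$, the nearest point projection is injective on the good points, with Jacobian close to $1$. Therefore $\frac45kF_{0,1}(S)\le F_{0,1}(S)$, and $k=1$. This gives $\lim\Theta\le\sqrt{2\pi/e}<8/5$, a contradiction.
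\end{proof}

\begin{proof}[Proof of Theorem \ref{ray}]
Take $x_0=y$ and $t_0=0$. Then $\tau=-t$ and $\Theta(t)=F_{y/\sqrt\tau,1}(\Sigma)$. Fix $\ell_0\ge2$ so that $C/\ell_0\le1/20$ for the constant $C$ of Lemma \ref{decay}, and let $\varepsilon=\varepsilon(\ell_0)$. Both numbers are universal. Define $a$ by
\[
e^a\sqrt\tau=\ell=\ell_0\max\{1,e^V\tau^{1/4}\},
\]
and put $\tau_1=e^{-4V}$. Then $a\ge V$ at $\tau=2$, and $a'>0$ throughout. For $\tau<\tau_1$ we have $\ell=\ell_0$ and $a'=1/(2\tau)$. Moreover,
\[
\int_{\tau_1}^2\frac{\Theta}{\ell\tau}\,d\tau\le4\lambda .
\]
Integrate Lemma \ref{decay} from $\tau=2$ to $\tau=T<\tau_1$ and use \eqref{initial}. After multiplying by $2$ and adding $\varepsilon^{-1}\int\cE\,dt$ to both sides, we obtain
\[
\int_T^{\tau_1}\Big(\int_{\{\mu\sqrt\tau>\ell_0\}}\Phi+\frac{\tau\cE}\varepsilon-\frac\Theta{10}\Big)\frac{d\tau}\tau\le2D+C\lambda+C\int_{-2}^{-T}\cE\,dt .
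\]

Suppose that $\Theta(-T)>8/5$. Then $\Theta>8/5$ for all $\tau\ge T$. By Lemma \ref{single}, the expression in parentheses is at least $\Theta/10\ge1/10$. Hence
\[
\log\frac1T\le4V+20D+C\lambda+C\int_{-2}^{-T}\cE\,dt .
\]
By Proposition \ref{error}(a), this fails for some $T>0$ independent of $y$. If $\Sigma$ has finite genus, the right side is at most $CG$ by Proposition \ref{error}(b). In that case the inequality fails for $T=e^{-C'G}$, with $C'$ universal. In both cases we take $R_1=T^{-1/2}$.
\end{proof}

\section{The curvature estimate}\label{s:curv}

\begin{proof}[Proof of Theorem \ref{curv}]
Put $\varrho=1+r$ and $u=v-\log\varrho$. By (P2), it suffices to prove that $u\le CG$. Theorem \ref{main}(1), Lemma \ref{low} and (P2) already show that $\sup u<\infty$.

Let $B(x)$ be the ball of radius $1/\varrho(x)$ about $x$. On $4B(x)$, the functions $\varrho$ and $w$ are comparable to their values at $x$, and $|H|\le C\varrho(x)$. All integrals below are over $\Sigma$.

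\smallskip\noindent\textbf{Step 1:} \emph{For every $x$,}
\begin{equation}\label{local}
\int_{B(x)}|\nabla u|^2\le CG,\qquad \varrho(x)^2\int_{B(x)}(u-CG)_+\le CG .
\end{equation}

The first estimate follows from \eqref{riccati}, (P1) and \eqref{GB}, with $\chi$ supported in $2B(x)$. For $|x|\le1$, the second follows from Proposition \ref{core}.

For $|x|\ge1$, let $x_0=x/|x|$, and choose $t_0\in[-1,0)$ with $t_0-t_0^2=-|x|^{-2}$. Then $|t_0|$ is comparable to $|x|^{-2}$. Apply Lemma \ref{decay} with the constant $a=V+\log(1/|t_0|)$. We have $\ell\ge\sqrt\tau/|t_0|$, so $\int_{t_0^2}^2\Theta\ell^{-1}\tau^{-1}d\tau\le2\lambda$. By \eqref{initial} and Proposition \ref{error}(b),
\[
\int_{M_t}(v-a)_+\Phi\le CG\qquad\text{at }t=t_0-t_0^2 .
\]
At this time $M_t=\Sigma/|x|$, and $\Phi\ge c|x|^4$ on $B(x)/|x|$. Scaling back gives the second estimate.

\smallskip\noindent\textbf{Step 2:} \emph{An $L^2$ estimate.}

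Let $h=(u-KG)_+$, where $K$ is a large universal constant. By \eqref{local}, the set $\{h>0\}\cap2B(x)$ has area at most $CK^{-1}\varrho(x)^{-2}$. Let
\[
Q=\sup_x\varrho(x)^2\int_{B(x)}h^2<\infty .
\]
Take a cutoff $\chi$ which equals $1$ on $B(x)$ and is supported in $2B(x)$, with $|\nabla\chi|\le C\varrho(x)$. The Michael--Simon inequality \cite{MS} states that $\int\psi^2\le C(\int|\nabla\psi|+|H\psi|)^2$ for compactly supported $\psi$. Apply it to $\psi=\chi h$, and use the Cauchy--Schwarz inequality on the support. This gives $Q\le CK^{-1}(G+Q)$. For large $K$ we conclude that $Q\le CG$, and hence
\begin{equation}\label{energy}
\int|\nabla\psi|^2\le CG .
\end{equation}

\smallskip\noindent\textbf{Step 3:} \emph{A capacity argument.}

Let $L=\sup u$, and suppose that $L>2KG+4$. Choose $x\in\Sigma$ with $u(x)\ge L-1$. Rescale $\Sigma$ by the factor $e^L\varrho(x)$. By (P2) and elliptic estimates, near $x$ it becomes a single graph of definite size with bounded derivatives. So (P3) shows that $u\ge L-2$ on a subset of $B(x)$ of area at least $ce^{-2L}\varrho(x)^{-2}$. The function $\psi$ of Step 2 exceeds $L/2$ on this subset.

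Let $m(s)=\area\{\psi>s\}$ and $I(s)=\int_{\{\psi=s\}}|\nabla\psi|$. Since $K$ is large, the mean curvature term in the Michael--Simon inequality can be absorbed on the sets $\{\psi>s\}$. With the coarea formula, this gives for almost every $s$
\[
c\,m(s)\le\big(\operatorname{Length}\{\psi=s\}\big)^2\le-m'(s)I(s).
\]
By the Cauchy--Schwarz inequality and \eqref{energy},
\[
\frac{L^2}4\le C\int_0^{L/2}I\,ds\int_0^{L/2}\frac{-m'}m\,ds\le CG\log\frac{m(0)}{m(L/2)}\le CGL .
\]
Thus $L\le CG$.
\end{proof}

\appendix
\section{The two-point computation}\label{s:app}

We prove Proposition \ref{pde}. Write $\Box=\partial_t-\Delta$. Fix a point $x\in M_t$, with principal directions $e_1,e_2$ and principal curvatures $\kappa_1\ge\kappa_2$. Cases 1 and 2 below are the computations of \cite{And,ALM,Br1}. Case 3 treats the modification.

\begin{lemma}\label{barrier}
If $\delta$ is small enough, there is a smooth function $Z\le\mu_+$ near $(x,t)$, with equality at $(x,t)$, and there are numbers $\xi_1,\xi_2$ such that at $(x,t)$
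\begin{equation}\label{Zineq}
|\nabla_iZ-\xi_i|\le C|A|^2,\qquad \Box Z\le C|A|^3-\frac32\sum_i\frac{\xi_i^2}{Z-\kappa_i}.
\end{equation}
If $Z=\kappa_i$, then $\xi_i=0$ and the corresponding term is omitted.
\end{lemma}

\begin{proof}
If $\mu_+(x)=0$, take $Z\equiv0$. Otherwise, either $\mu_+(x)=\kappa_1$, or the supremum defining $\mu_+(x)$ is attained at some $y\ne x$. We take $\xi_i=\nabla_iZ$ unless we say otherwise.

\smallskip\noindent\textbf{Case 1:} \emph{$\mu_+(x)=\kappa_1>0$.}

Along the geodesic with velocity $e_1$ we have $Z_+=\kappa_1+\frac s3\nabla_1A_{11}+O(s^2)$, so $\nabla_1A_{11}=0$. Extend $e_1,e_2$ to an orthonormal frame by parallel transport in space and time. Put $Z=A(E,E)$, where $E=\cos\alpha\,e_1+\sin\alpha\,e_2$ and $\alpha(x,t)=0$. Since $\Box A=|A|^2A$ in this frame,
\[
\nabla Z=\nabla A_{11},\qquad \Box Z=|A|^2\kappa_1-4\langle\nabla\alpha,\nabla A_{12}\rangle+2(\kappa_1-\kappa_2)|\nabla\alpha|^2 .
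\]
If $\kappa_1>\kappa_2$, choose $\nabla\alpha=\nabla A_{12}/(\kappa_1-\kappa_2)$. The Codazzi equation $\nabla_1A_{12}=\nabla_2A_{11}$ then gives \eqref{Zineq}. If $\kappa_1=\kappa_2$, the first observation applies in every direction. Then $\nabla A=0$, and we take $\alpha=0$.

\smallskip
In the remaining cases the supremum is attained at $y\ne x$. Given an isometry $O:T_xM_t\to T_yM_t$, we let $y$ depend on nearby points by identifying normal coordinates through $O$, and we let both points follow the flow. Put
\[
Z=Z_+(x,y),\qquad p=x-y,\qquad d=|p|,\qquad \omega=p/d,\qquad \gamma=\langle\omega,\nu\rangle>0 .
\]
At the given point, $\Box p=0$ and $\nabla_ip=b_i:=e_i-Oe_i$. Also $\Box\nu=|A|^2\nu$ and $2\langle b_i,e_i\rangle=|b_i|^2$. Therefore
\begin{equation}\label{basic}
\Box d^2=-2\sum_i|b_i|^2,\qquad \Box\langle p,\nu\rangle=|A|^2\langle p,\nu\rangle-\sum_i\kappa_i|b_i|^2 .
\end{equation}

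\smallskip\noindent\textbf{Case 2:} \emph{$\gamma<1-2\delta$.}

Here $Zd^2=2\langle p,\nu\rangle$, and a sphere touches $M_t$ at both $x$ and $y$. Let $O$ be the reflection in $p^\perp$. With $p_i=\langle p,e_i\rangle$ we have $b_i=2p_ip/d^2$. From \eqref{basic},
\[
\nabla_iZ=-\frac{2(Z-\kappa_i)p_i}{d^2},\qquad \Box Z=|A|^2Z-J,\qquad
J=8\sum_i\frac{(Z-\kappa_i)p_i^2}{d^4}=2\sum_i\frac{(\nabla_iZ)^2}{Z-\kappa_i}.
\]
If $|A|\ge\delta Z$, then $|A|^2Z\le|A|^3/\delta$. If $|A|\le\delta Z$, then $Z\le2/d$ gives
\[
J\ge4Z(1-\gamma^2)/d^2\ge2\delta Z^3\ge4|A|^2Z .
\]
In both situations \eqref{Zineq} follows.

\smallskip\noindent\textbf{Case 3:} \emph{$\gamma\ge1-2\delta$.}

Put $h=\log f$ and $s=|\omega^T|=\sqrt{1-\gamma^2}\le2\sqrt\delta$. Then
\[
\log Z=\log2+h(\gamma)-\log d,\qquad 0\le h'\le2,\qquad h''=O(1/\delta).
\]
In this case the constants implied by $O(\cdot)$ do not depend on $\delta$.

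Since $y$ is a critical point of $Z_+(x,\cdot)$, a unit normal $n$ at $y$ is a positive multiple of
\[
\omega+h'(\gamma\omega-\nu)=(\gamma-h's^2)\nu+(1+\gamma h')\omega^T .
\]
So the angle between $n$ and $\nu$ is comparable to $s$. Let $m=(\nu+n)/|\nu+n|$, and let $O$ be the reflection in $m^\perp$. Then $b_i=2\langle e_i,m\rangle m$ and $|m-\omega|=O(s)$. The number $b=(\sum|b_i|^2)^{1/2}$ is comparable to $s$. By \eqref{basic},
\begin{equation}\label{logd}
|\nabla\log d|\le\frac bd,\qquad \Box\log d=\big(2\langle\omega,m\rangle^2-1\big)\frac{b^2}{d^2}=(1+O(\delta))\frac{b^2}{d^2}.
\end{equation}
Moreover, $|\nabla\omega|=O(s^2/d)$ and $\langle\nabla\omega,\nu\rangle=\langle\nabla\omega,\nu-\omega\rangle=O(s^3/d)$. The equation $\Box p=0$ gives $\Box\omega=|\nabla\omega|^2\omega+2\nabla_{\nabla\log d}\,\omega$. It follows that
\[
\nabla\gamma=O\big(s^3/d+s|A|\big),\qquad \Box\gamma=O\big(s^4/d^2+|A|^2\big).
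\]
Since $s^2h''=O(1)$, the same two bounds hold for $\nabla(h(\gamma))$ and $\Box(h(\gamma))$.

Suppose first that $|A|\le\delta Z$. If $\gamma\ge1-\delta$, the derivatives of $h(\gamma)$ vanish. Otherwise $s^2\ge\delta$, and hence $|A|\le2s^2/d$. Either way,
\[
\nabla(h(\gamma))=O(\delta b/d),\qquad \Box(h(\gamma))=O(\delta b^2/d^2).
\]
Together with \eqref{logd}, this gives
\[
\Box Z=Z\big(\Box\log Z-|\nabla\log Z|^2\big)\le-(2-O(\delta))\frac{|\nabla Z|^2}Z .
\]
Since $Z-\kappa_i\ge(1-\delta)Z$, we obtain \eqref{Zineq} when $\delta$ is small. This fixes $\delta$.

If instead $|A|\ge\delta Z$, then $1/d\le Z\le C|A|$. The estimates above give $|\nabla Z|\le C|A|^2$ and $|\Box Z|\le C|A|^3$. So \eqref{Zineq} holds with $\xi_i=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pde}]
Reversing $\nu$ exchanges $\mu_+$ and $\mu_-$ and changes the signs of the $\kappa_i$. So Lemma \ref{barrier} gives functions $Z^\pm\le\mu_\pm$ and numbers $\xi_i^\pm$. Put $Y=Z^++Z^-$. Then $Y\le\mu$, with equality at the given point. There the denominators $Z^+-\kappa_i$ and $Z^-+\kappa_i$ add up to $\mu$. By the Cauchy--Schwarz inequality and (P1),
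\[
\Box Y\le C|A|^3-\frac32\,\frac{|\xi^++\xi^-|^2}\mu\le C|A|^3-\frac54\,\frac{|\nabla Y|^2}\mu .
\]
Hence $\Box\log Y\le C|A|^3/\mu-\frac14|\nabla\log Y|^2$.

Since $\log Y$ touches $v$ from below, \eqref{parab} holds wherever $v$ is twice differentiable. By (P3), $v$ is locally semiconvex. It is therefore twice differentiable almost everywhere, and the singular part of $\Delta v$ is nonnegative. So \eqref{parab} holds in the sense of distributions.

Finally, $v(x,t)=v(x/\sqrt{-t},-1)-\frac12\log(-t)$. Thus $\Box v=\frac12-\cL v$ at $t=-1$, which gives the inequality on $\Sigma$.
\end{proof}

\end{document}
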